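\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{claim}[definition]{Claim}

\title{Tight Cell-Probe Lower Bounds for Planar Point Location\\ and Nearest Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharya, Henzinger and Neumann~\cite{BHN} prove dynamic lower bounds by applying cell sampling within a hierarchy of time intervals. We replace the time intervals by scales of numerical precision, and obtain lower bounds for two classical static problems with $w$-bit coordinates and $w$-bit cells.
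\begin{enumerate}
\item Planar point location with polynomial space requires $\Omega(\lg n/\lg\lg n)$ probes per query for every $w\ge\lg^3 n$. With $w=\Theta(\lg n)$ and space $n\lg^{O(1)}n$, it requires $\Omega((\lg n/\lg\lg n)^{1/3})$ probes. This holds even for deciding, with error probability $1/3$, whether a point lies in a simple polygon.
\item The same bounds hold for exact Euclidean nearest neighbor search in the plane.
\end{enumerate}
The first bound matches the linear-space data structures of Chan and \Pat~\cite{CP1}, and so determines the complexity of both problems as a function of $n$. To our knowledge, the only earlier lower bounds were those inherited from predecessor search, which do not exceed $O(\lg\lg n)$ when $w$ is polylogarithmic.
\end{abstract}

\section{Introduction}

In \emph{planar point location}, we store a polygonal subdivision with at most $n$ vertices, and a query asks which face contains a given point. In \emph{planar nearest neighbor search}, also called the post office problem, we store at most $n$ sites, and a query asks for the site closest to a given point. On the line, both problems become predecessor search. This paper asks how much the second dimension costs.

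\smallskip\noindent{\bf The Cell-Probe Model.}
A data structure in Yao's model~\cite{Yao} represents its input by $S\le 2^w$ cells of $w$ bits. A query algorithm, fixed before the input is known, reads cells adaptively and pays only for the number of cells it reads. Coordinates are $w$-bit integers, and we assume $w\ge 10\lg n$ and $S\ge n$. A randomized data structure is a distribution over deterministic ones that answers each query on each input correctly with probability at least $2/3$. Lower bounds in this model apply to the word RAM with any instruction set.

\smallskip\noindent{\bf Previous Work.}
Linear space and $O(\lg n)$ query time are classical for point location~\cite{Kirk}, and carry over to nearest neighbors through the Voronoi diagram. Chan and \Pat~\cite{CP1} reduced the query time to
\begin{equation}\label{eq:CP}
O\Big(\min\Big\{\frac{\lg n}{\lg\lg n},\ \sqrt{\frac{w}{\lg w}}\Big\}\Big),
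\end{equation}
still with linear space. Much more is possible in one dimension. Predecessor search takes $O(\min\{\lg w,\ 1+\lg n/\lg w\})$ time with linear space~\cite{Willard,FW}, and $O(\sqrt{\lg n/\lg\lg n})$ time with polynomial space~\cite{BF}; its exact trade-off is known~\cite{PT1,PT2}. Much more is also possible offline: $n$ point location queries given in advance can be answered in $2^{O(\sqrt{\lg\lg n})}$ time each~\cite{CP2}. It has remained open whether \eqref{eq:CP} can be improved, and even whether point location is harder than predecessor search at all.

Our tools come from dynamic lower bounds. Larsen~\cite{Larsen} combined the chronogram of Fredman and Saks~\cite{FS} with the cell sampling of Panigrahy, Talwar and Wieder~\cite{PTW}. Weinstein and Yu~\cite{WY} made the combination work for amortized bounds, and Ko~\cite{Ko1,Ko2} recently matched these bounds for problems with one-bit answers. Bhattacharya, Henzinger and Neumann~\cite{BHN} reduced the method to a single property of the input. It concerns two neighboring parts of a hierarchy whose sizes differ by a polylogarithmic factor. The cells used by the smaller part can be written down in full, since they are too few to describe the randomness of the larger part. A general theorem then adds up the contributions of all levels.

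\smallskip\noindent{\bf Static geometric lower bounds.}
A single round of cell sampling cannot work for point location, because every answer has a certificate of $O(1)$ cells, namely a trapezoid containing the query. What is hard is finding the certificate. We therefore build a hierarchy of ever thinner bundles of lines, where each level has polylogarithmically more bundles than the previous one, and we take one sample of cells per level. The samples for the earlier levels are too small to describe the directions of the bundles at the current level. A Fourier estimate shows that, without the direction of a bundle, the next probe cannot tell the lines inside it apart. Each level thus costs one probe.

\smallskip\noindent{\bf Remark.}
We use the template of~\cite{BHN}, but none of its theorems. Removing probes one at a time goes back to round elimination~\cite{MNSW}, and doing so by publishing sampled cells is due to \Pat{} and Thorup~\cite{PT1,PT2}. Our weights are Horvitz--Thompson estimators~\cite{HT}. Lemma~\ref{lem:radon} is a form of the classical fact that the planar Radon transform gains half a derivative~\cite{Natterer}. A related phenomenon, which suggested our instance, is that matrices of sign-rank three can have exponentially small discrepancy~\cite{HHL}.

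\subsection{Our Results}\label{sec:results}

We identify the points with $w$-bit coordinates with the grid of spacing $\rho:=2^{2-w}$ in $[-2,2)^2$. A real point of this square is turned into a query by rounding both coordinates down.

Let $L\ge 300$ and $K\ge1$ be integers, and put $B:=12L^{12}$. A \emph{hierarchy} $\H$ is an ordered forest of $K$ complete $B$-ary trees, with the roots at level $1$ and the leaves at level $L$. Every node $v$ carries a line, given as an affine function $\ell_v$ that maps $[0,1]$ into $[0,1]$. Level $j$ has $n_j:=KB^{j-1}$ nodes. We number the leaves $1,\dots,N$ from left to right, where $N:=n_L$, and we require $N\le S$. Let $p$ be the largest power of two with $p\le K/S$. Then $p\le B^{-(L-1)}$.

In the \emph{parity game} on $\H$, a leaf $k$ and a real $x\in[0,1)$ are chosen uniformly and independently. The query is $(x,\ell_k(x))$, and the correct answer is $k\bmod 2$.

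Fix a deterministic query algorithm $\A$ that makes exactly $t:=L-2$ probes and outputs a bit. A \emph{table} $C$ is a set of records $(i,c,z,e)$, with at most one record for each pair $(i,c)$. Here $i\in\{1,\dots,t\}$, $c$ is an address, $z\in\{0,1\}^w$, and $e\in\{0,\dots,\lg(1/p)\}$. Such a record says that if the $i$th probe goes to $c$, then it returns $z$ and has weight $2^e$.

For $1\le j\le t+1$ and a point $q$, simulate the first $j-1$ probes of $\A$ on $q$ using $C$. If a record is missing, or $q\notin[-2,2)^2$, put $W_{C,j}(q):=0$. Otherwise let $W_{C,j}(q)$ be the product of the weights of these probes. In that case, let $\nxt_{C,j}(q)$ be the address of the $j$th probe if $j\le t$, and the output bit if $j=t+1$. The \emph{profile} of a node $v$ is the nonnegative vector with entries
\[
\mu^{C,j}_v(c):=\int_0^1 W_{C,j}(x,\ell_v(x))\cdot\mathbf 1\big[\nxt_{C,j}(x,\ell_v(x))=c\big]\,dx .
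\]

\begin{definition}\label{def:opaque}
A node $v$ at level $j\le t+1$ is ``flat'' for a table $C$ if $\|\mu^{C,j}_k-\mu^{C,j}_v\|_2\le p$ for every leaf $k$ below $v$. The hierarchy $\H$ is ``opaque'' to $\A$ if the following holds for all $1\le j\le t+1$.
\begin{itemize}
\item For every table $C$ with at most $n_j/L^4$ records, all but at most $n_j/L^2$ nodes at level $j$ are flat for $C$.
\end{itemize}
\end{definition}

The definition refers to the query algorithm but not to the memory. It can be read as follows.

\begin{claim}[Informal]
A set of cells that is much smaller than level $j$ cannot direct the next probe toward any particular leaf below a typical node of level $j$.
\end{claim}

Our general theorem turns this property of single levels into a lower bound. We prove it in Section~\ref{sec:framework}.

\begin{theorem}\label{thm:framework}
If $\H$ is opaque to $\A$, then for every content of the memory, $\A$ errs in the parity game on $\H$ with probability at least $1/2-5/L$.
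\end{theorem}

To apply it, we need opaque hierarchies whose leaves can be drawn without crossings. Write $\ell_k(x)=a_kx+b_k$ for the line of leaf $k$, and put $d_k:=b_{k+1}-b_k$ and $d:=2^{-w/5}$. We call $\H$ \emph{separated} if $0\le a_k\le1/4$, $d_k\ge d$ and $|a_{k+1}-a_k|\le d_k/4$ for all $k$. The gaps $\Gamma_k:=\ell_{k+1}-\ell_k$ then satisfy
\begin{equation}\label{eq:gap}
\tfrac34 d_k\le \Gamma_k(x)\le \tfrac54 d_k\qquad\text{for all }x\in[-1,1].
\end{equation}
All our bounds are stated in terms of
\begin{equation}\label{eq:tau}
\tau:=\min\Big\{\frac{\lg n}{\lg\lg n},\ \Big(\frac{w}{\lg w}\Big)^{1/3},\ \sqrt{\frac{w}{\lg(2S/n)}}\Big\}.
\end{equation}

\begin{theorem}\label{thm:exists}
Suppose that $L:=\lfloor\tau/20\rfloor\ge300$. There is a distribution over separated hierarchies with $L$ levels and $N\le n/4$ leaves such that, for every fixed $\A$, the hierarchy is opaque to $\A$ with probability at least $1-1/w$.
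\end{theorem}

The proof is in Section~\ref{sec:exists}. Together, Theorems~\ref{thm:framework} and~\ref{thm:exists} give the following.

\begin{corollary}\label{cor:game}
On this distribution, every algorithm that makes at most $L-2$ probes errs in the parity game with probability more than $0.47$. The algorithm may be randomized, and the memory may depend arbitrarily on $\H$ and on the random coins.
\end{corollary}
\begin{proof}
Fix the coins and pad the algorithm to exactly $L-2$ probes. It errs with probability at least $(1-1/w)(1/2-5/L)>0.47$, because $w\ge L\ge300$.
\end{proof}

\smallskip\noindent{\bf Our Result on Planar Point Location.}

\smallskip\noindent
The lower bound holds already for subdivisions with two faces. See Section~\ref{sec:polygon} for the proof.

\begin{theorem}\label{thm:polygon}
A randomized data structure that stores a simple polygon with at most $n$ vertices in $S$ cells, and decides whether a query point lies in it, has query time $\Omega(\tau)$.
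\end{theorem}

\smallskip\noindent{\bf Our Result on Nearest Neighbor Search.}

\smallskip\noindent
Here a query may return either the index or the coordinates of a nearest site. See Section~\ref{sec:nn} for the proof.

\begin{theorem}\label{thm:nn}
A randomized data structure that stores at most $n$ sites in the plane in $S$ cells, and answers exact Euclidean nearest neighbor queries, has query time $\Omega(\tau)$.
\end{theorem}

\begin{corollary}\label{cor:tight}
For every $w\ge\lg^3n$, the optimal query time for planar point location and for planar nearest neighbor search is $\Theta(\lg n/\lg\lg n)$, with linear as well as with polynomial space. For $w=\Theta(\lg n)$ and $S=n\lg^{O(1)}n$, it is $\Omega((\lg n/\lg\lg n)^{1/3})$.
\end{corollary}
\begin{proof}
Evaluate \eqref{eq:tau} in both cases. The upper bound is \eqref{eq:CP}.
\end{proof}

For small words our bound does not match \eqref{eq:CP}: the exponent is $1/3$ rather than $1/2$. We leave this gap open.

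Since Theorem~\ref{thm:framework} holds for every memory content, our bounds also survive amortization. In particular, online point location is harder than the offline problem of~\cite{CP2}.

\begin{corollary}
For both problems, an always correct data structure that may rewrite its $S$ cells during queries needs $\Omega(m\tau)$ expected probes on some input and some online sequence of $m$ queries, for every $m\ge1$.
\end{corollary}
\begin{proof}
We may assume $L\ge300$. Use the inputs of Sections~\ref{sec:polygon} and~\ref{sec:nn}, and draw $m$ independent queries from the parity game. Given $\H$, each query is independent of the memory that it encounters. Cut off its execution after $L-2$ probes. By Corollary~\ref{cor:game}, the truncated algorithm errs with probability more than $0.47$. It can err only when the full algorithm makes more than $L-2$ probes.
\end{proof}

\section{Proof of Theorem~\ref{thm:framework}}\label{sec:framework}

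Fix an opaque hierarchy $\H$ and a memory content $M$. We sample tables $\emptyset=C_0\subseteq C_1\subseteq\dots\subseteq C_t$ in $t$ rounds, where round $j$ serves the $j$th probe. The \emph{mass} of a leaf $k$ after round $j$ is
\[
m_j(k):=\int_0^1W_{C_j,j+1}(x,\ell_k(x))\,dx=\big\|\mu_k^{C_j,j+1}\big\|_1 .
\]
Initially $m_0(k)=1$. We will show that most masses stay close to $1$, although each table is small compared with the next level.

\smallskip\noindent{\bf Round $j$.} Write $\mu_k$ for $\mu_k^{C_{j-1},j}$.

\noindent{\bf Step 1.} For every node $v$ at level $j$, choose a \emph{representative} leaf $r(v)$ below $v$ with $m_{j-1}(r(v))\le2$, if there is one. Put $h(c):=\sum_v\mu_{r(v)}(c)$, summing over the nodes that have a representative. Then $\sum_ch(c)\le2n_j$.

\noindent{\bf Step 2.} For every address $c$, let $p_c$ be the smallest power of two that is at least $\min\{1,\ p+L^6h(c)\}$. Then $p\le p_c\le1$.

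\noindent{\bf Step 3.} Draw independent bits $\xi_c$ with $\Pr[\xi_c=1]=p_c$. Obtain $C_j$ from $C_{j-1}$ by adding the record $(j,c,M[c],\lg(1/p_c))$ for every $c$ with $\xi_c=1$.

\smallskip
All records hold true contents, so a simulation of positive weight agrees with the execution of $\A$ on $M$. If the $j$th probe of that execution on a query $q$ goes to $c$, then
$W_{C_j,j+1}(q)=W_{C_{j-1},j}(q)\cdot\xi_c/p_c$.
The last factor has mean $1$ given $C_{j-1}$. Hence
\begin{equation}\label{eq:unbiased}
\E\big[W_{C_t,t+1}(q)\big]=1\ \text{ for every query }q,
\qquad\text{and}\qquad
m_j(k)=\sum_c\mu_k(c)\,\frac{\xi_c}{p_c}.
\end{equation}
For the rest of the section, $k$ is a uniformly random leaf, independent of the tables.

\begin{claim}\label{cl:flat}
For $1\le j\le t+1$, the level-$j$ ancestor of $k$ is flat for $C_{j-1}$ with probability at least $1-2/L^2$.
\end{claim}
\begin{proof}
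Since $pS\le K\le n_i$, the expected number of records added in round $i$ is at most $2(pS+2L^6n_i)\le6L^6n_i$. Therefore
\[
\E|C_{j-1}|\le6L^6\sum_{i<j}n_i\le12L^6n_j/B=n_j/L^6 .
\]
By Markov's inequality, $|C_{j-1}|>n_j/L^4$ has probability at most $1/L^2$. Otherwise Definition~\ref{def:opaque} applies to $C_{j-1}$, and the ancestor of $k$ is a uniformly random node of level $j$.
\end{proof}

\begin{claim}\label{cl:variance}
Fix $C_{j-1}$ and $k$, where $j\le t$. If $m_{j-1}(k)\le2$ and the level-$j$ ancestor $v$ of $k$ is flat for $C_{j-1}$, then $m_j(k)$ has mean $m_{j-1}(k)$ and variance at most $5/L^6$.
\end{claim}
\begin{proof}
The mean is given by \eqref{eq:unbiased}. The node $v$ has a representative $r$, because $k$ is a candidate. Flatness gives $\|\mu_k-\mu_r\|_2\le2p$. Addresses with $p_c=1$ contribute no variance, and all others satisfy $p_c\ge\max\{p,\ L^6\mu_r(c)\}$. So the variance is at most
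\begin{align*}
\sum_{c:\,p_c<1}\frac{\mu_k(c)^2}{p_c}
&\le 2\sum_{c:\,p_c<1}\frac{\mu_r(c)^2}{p_c}+\frac{2\|\mu_k-\mu_r\|_2^2}{p}\\
&\le\frac{2\|\mu_r\|_1}{L^6}+8p\ \le\ \frac5{L^6}.
\end{align*}
The last inequality uses $\|\mu_r\|_1\le2$ and $p\le1/B$.
\end{proof}

\begin{claim}\label{cl:mass}
With probability at least $1-7/L$, we have $m_t(k)\ge1-1/L$.
\end{claim}
\begin{proof}
Let $G_j$ be the event $|m_j(k)-1|\le j/L^2$. The event $G_0$ always holds. Suppose that $G_{j-1}$ holds and that the level-$j$ ancestor of $k$ is flat for $C_{j-1}$. By Claim~\ref{cl:variance} and Chebyshev's inequality, $|m_j(k)-m_{j-1}(k)|>1/L^2$ then has probability at most $5/L^2$. With Claim~\ref{cl:flat}, this gives $\Pr[G_{j-1}\wedge\neg G_j]\le7/L^2$. Now sum over the $t<L$ rounds.
\end{proof}

It remains to bound the error probability $\varepsilon$ of $\A$. Pair each odd leaf with the next leaf, and let $k'$ be the partner of $k$. Since $B$ is even, $k$ and $k'$ have the same parent, which lies at level $L-1=t+1$. Write $\mu$ for $\mu^{C_t,t+1}$ and put $\chi:=k\bmod2$. By \eqref{eq:unbiased}, we have $\varepsilon=\E[\mu_k(1-\chi)]$. The leaf $k'$ is also uniform and has the opposite parity, so
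\[
2\varepsilon=\E\big[\mu_k(1-\chi)+\mu_{k'}(\chi)\big].
\]
By Claims~\ref{cl:flat} and~\ref{cl:mass}, with probability at least $1-8/L$ the parent is flat for $C_t$ and $m_t(k)\ge1-1/L$. In this event,
\[
\mu_k(1-\chi)+\mu_{k'}(\chi)\ \ge\ \mu_k(1-\chi)+\mu_k(\chi)-2p\ =\ m_t(k)-2p\ \ge\ 1-2/L .
\]
Outside this event the sum is nonnegative. Thus $2\varepsilon\ge(1-8/L)(1-2/L)\ge1-10/L$, which proves Theorem~\ref{thm:framework}.

\section{Proof of Theorem~\ref{thm:exists}}\label{sec:exists}

We keep the notation of Section~\ref{sec:results}, with $L=\lfloor\tau/20\rfloor\ge300$, and choose
\[
K:=\Big\lfloor\frac{n}{4B^{L-1}}\Big\rfloor,\qquad
\Delta:=\Big\lfloor\frac{w}{10L}\Big\rfloor,\qquad
\delta:=2^{-\Delta},\qquad
s_j:=\frac{\delta^{j-1}}{20K}.
\]
Each term of \eqref{eq:tau} yields one estimate. The first gives $B\le(\lg n)^{13}$ and $B^L\le n^{13/20}\le n/4$. Hence $K\ge1$ and $n/8\le N\le n/4$. The other two give
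\begin{equation}\label{eq:w}
w\ge8000L^3\lg w\qquad\text{and}\qquad w\ge400L^2\lg(2S/n).
\end{equation}
Since $1/p\le2S/K\le(16S/n)B^{L-1}$ and $B\le w^{13}$, we have $\lg(1/p)\le4\lg(2S/n)+13L\lg w$. By \eqref{eq:w}, it follows that $44L^2\lg(1/p)\le w$. Also $\Delta\ge w/(11L)$. Therefore $\Delta\ge4L\lg(1/p)$, that is,
\begin{equation}\label{eq:delta}
\delta\le p^{4L},\qquad\text{and in particular}\quad 24B\delta\le1 .
\end{equation}

\subsection{Defining the random hierarchy $\H$}

For every node $v$, draw $\alpha_v$ and $\beta_v$ independently and uniformly from the real interval $[0,1]$. If $v$ is at level $j$ and is the $i$th child of $u$, put
\[
\ell_v(x):=\ell_u(x)+s_j\,(10i+\alpha_vx+\beta_v).
\]
For the $i$th root, use the same formula with $j=1$ and $\ell_u=0$.

Let $k$ be a leaf below a node $v$ at level $j$. Summing the geometric series over the deeper levels gives
\begin{equation}\label{eq:psi}
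\ell_k=\ell_v+s_j\psi,\qquad\text{where }0\le\psi(x)\le24B\delta\le1\text{ for }x\in[0,1].
\end{equation}
The function $\psi$ is affine with slope in $[0,2\delta]$, and it depends only on the choices at levels greater than $j$.

We check that $\H$ is always separated. On $[0,1]$, all lines take values between $0$ and $s_1(10K+3)<1$. Their slopes lie between $0$ and $2s_1\le1/4$. Let $j$ be the first level at which the ancestors of the leaves $k$ and $k+1$ differ. By \eqref{eq:psi}, we have $d_k\ge(10-1-1)s_j=8s_j$ and $|a_{k+1}-a_k|\le2s_j\le d_k/4$. Finally, $8s_j\ge8s_L\ge2^{-w/10}/n\ge d$.

\subsection{Proving that $\H$ is opaque}

Fix $\A$ and a level $j\le t+1$. As in a chronogram argument, we also fix the random choices at all other levels. The main step is the following lemma, which we prove in Section~\ref{sec:node}.

\begin{lemma}\label{lem:node}
Fix a table $C$ and a node $v$ at level $j$. Over the choice of $(\alpha_v,\beta_v)$, the node $v$ fails to be flat for $C$ with probability at most $2^{-\Delta/2}$.
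\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm:exists}.}
For a fixed table, the flatness of $v$ depends only on $(\alpha_v,\beta_v)$. These events are therefore independent across the nodes of level $j$. By Lemma~\ref{lem:node}, the probability that more than $n_j/L^2$ of the nodes are not flat is at most $2^{n_j}\cdot2^{-\Delta n_j/(2L^2)}$.

There are at most $t\cdot S\cdot2^w\cdot(w+2)<2^{3w}$ possible records. So there are at most $2^{3wn_j/L^4}$ tables with at most $n_j/L^4$ records. By a union bound, level $j$ violates Definition~\ref{def:opaque} with probability at most $2^{-\theta n_j}$, where
\[
\theta=\frac{\Delta}{2L^2}-\frac{3w}{L^4}-1
\ \ge\ \frac{w}{L^3}\Big(\frac1{22}-\frac1{100}-\frac1{100}\Big)
\ \ge\ \frac{w}{40L^3}\ \ge\ 2\lg w .
\]
Here we used $\Delta\ge w/(11L)$, $L\ge300$ and \eqref{eq:w}. There are at most $w$ levels, so $\H$ fails to be opaque with probability at most $1/w$. \qed

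\subsection{Proof of Lemma~\ref{lem:node}}\label{sec:node}

We need the fact that the integral of a function along a random line barely changes when the line is moved slightly. This is where the second dimension matters, since the statement is false if the lines all have the same slope. The proof is in Section~\ref{sec:radon}.

\begin{lemma}\label{lem:radon}
Let $g:[0,1]\times\R\to\R$ be bounded and measurable with bounded support, and let $\psi:[0,1]\to[-\gamma,\gamma]$ be measurable. Then
\[
\iint_{\R^2}\Big|\int_0^1\big(g(x,\alpha x+\beta+\psi(x))-g(x,\alpha x+\beta)\big)\,dx\Big|^2d\alpha\,d\beta\ \le\ 4\pi\gamma\,\|g\|_2^2 .
\]
\end{lemma}

Let $v$ be the $i$th child of $u$, or the $i$th root with $\ell_u=0$. We rescale the region in which the lines below $v$ can lie. For $(x,y)\in[0,1]\times[0,3]$, let $q(x,y):=(x,\ \ell_u(x)+s_j(10i+y))$ and put
\[
g_c(x,y):=W_{C,j}(q(x,y))\cdot\mathbf 1\big[\nxt_{C,j}(q(x,y))=c\big].
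\]
Put $g_c:=0$ elsewhere. These functions do not depend on $(\alpha_v,\beta_v)$. At each point at most one of them is nonzero, and its value is at most $p^{-t}$. Hence $\sum_c\|g_c\|_2^2\le3p^{-2t}$.

Let $k$ be a leaf below $v$, and let $\psi$ be as in \eqref{eq:psi}. Then
\[
\mu_v^{C,j}(c)=\int_0^1g_c(x,\alpha_vx+\beta_v)\,dx,\qquad
\mu_k^{C,j}(c)=\int_0^1g_c(x,\alpha_vx+\beta_v+\psi(x))\,dx .
\]
The pair $(\alpha_v,\beta_v)$ has density at most $1$ on $\R^2$. Applying Lemma~\ref{lem:radon} with $\gamma=24B\delta$ and summing over $c$, we get
\[
\E\big\|\mu_k^{C,j}-\mu_v^{C,j}\big\|_2^2\ \le\ 4\pi\cdot24B\delta\cdot3p^{-2t}\ \le\ 1000B\,\delta\,p^{-2t}.
\]
There are at most $B^{L-1}$ leaves below $v$. By Markov's inequality and a union bound, $v$ is not flat with probability at most
\[
1000B^L\,\delta\,p^{-2t-2}\ \le\ \delta\,p^{-2L}\ \le\ \sqrt\delta=2^{-\Delta/2}.
\]
The first inequality holds because $1000B^L\le B^{2L-2}\le p^{-2}$ and $t=L-2$. The second is \eqref{eq:delta}. This proves Lemma~\ref{lem:node}.

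\subsection{Proof of Lemma~\ref{lem:radon}}\label{sec:radon}

Put $f(x,y):=g(x,y+\psi(x))-g(x,y)$ and $F(\alpha,\beta):=\int_0^1f(x,\alpha x+\beta)\,dx$. We must bound $\iint|F|^2$. Let a hat denote the Fourier transform in the second variable, so that $\hat f(x,\omega)=\int f(x,y)e^{-2\pi\mathrm{i}\omega y}dy$. By Fubini's theorem,
\[
\hat F(\alpha,\omega)=\int_0^1\hat f(x,\omega)\,e^{2\pi\mathrm{i}\,\alpha\omega x}\,dx .
\]
For fixed $\omega\ne0$, the right side is the inverse Fourier transform of $x\mapsto\hat f(x,\omega)$, extended by zero outside $[0,1]$, evaluated at $\alpha\omega$. Plancherel's theorem and a change of variable give
\[
\int_\R|\hat F(\alpha,\omega)|^2d\alpha=\frac1{|\omega|}\int_0^1|\hat f(x,\omega)|^2dx .
\]
Next, $\hat f(x,\omega)=(e^{2\pi\mathrm{i}\omega\psi(x)}-1)\,\hat g(x,\omega)$. For real $\phi$ we have $|e^{\mathrm{i}\phi}-1|\le\min\{2,|\phi|\}$, and so $|e^{\mathrm{i}\phi}-1|^2\le2|\phi|$. Hence $|\hat f(x,\omega)|^2\le4\pi\gamma|\omega|\,|\hat g(x,\omega)|^2$, and the factor $|\omega|$ cancels. Using Plancherel's theorem in the second variable for $F$ and for $g$, we conclude that
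\[
\iint|F|^2=\iint|\hat F|^2\le4\pi\gamma\int_\R\int_0^1|\hat g(x,\omega)|^2\,dx\,d\omega=4\pi\gamma\|g\|_2^2 .
\]

\section{Proof of Theorem~\ref{thm:polygon}}\label{sec:polygon}

If $\lfloor\tau/20\rfloor<300$, then $\tau=O(1)$ and the bound is trivial. Otherwise, draw $\H$ as in Theorem~\ref{thm:exists}. We build a polygon shaped like a comb. Its spine is the rectangle $[-3/2,-1]\times[-1,3/2]$. For every odd leaf $k$, we attach the tooth
\[
\big\{(x,y):\ -1\le x\le1,\ \ |y-\ell_k(x)|\le d/4\big\}.
\]
Since $-1/4\le\ell_k(-1)\le1$, each tooth starts on the right side of the spine. By \eqref{eq:gap}, the teeth are at vertical distance at least $d$ from each other, and the line of an even leaf stays at vertical distance at least $d/2$ from every tooth. So the union is a simple polygon with $2N+4\le n$ vertices.

The $x$-coordinates of the vertices are grid values. Round their $y$-coordinates down to the grid, which moves each edge vertically by less than $\rho$. Rounding a query keeps its $x$-coordinate in $[0,1)$, and changes its vertical distance to any line $\ell_k$ by less than $2\rho$. We have $3\rho<d/4$. Hence the polygon remains simple, and a query generated from leaf $k$ lies in it exactly when $k$ is odd.

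A data structure for this polygon therefore wins the parity game with probability at least $2/3$. By Corollary~\ref{cor:game}, its query time exceeds $L-2=\Omega(\tau)$.

\section{Proof of Theorem~\ref{thm:nn}}\label{sec:nn}

As before, we may assume $L\ge300$ and draw $\H$ as in Theorem~\ref{thm:exists}. We place one site on the line of each leaf, so that the Voronoi cell of the site contains all queries generated from that leaf.

\subsection{Defining the sites}

Let $P_1:=(0,b_1)$. Given the site $P_k=(u_k,\ell_k(u_k))$, move perpendicularly to $\ell_k$ until $\ell_{k+1}$ is reached:
\[
P_{k+1}:=P_k+\lambda_k\,(-a_k,1),\qquad\lambda_k:=\frac{\Gamma_k(u_k)}{1+a_ka_{k+1}} .
\]
We claim that $u_k\in[-1,0]$ for all $k$. If this holds for $u_1,\dots,u_k$, then \eqref{eq:gap} gives $d_i/2\le\lambda_i\le5d_i/4$ for all $i\le k$. Since $\sum_id_i\le1$, we get $u_{k+1}=-\sum_{i\le k}a_i\lambda_i\in[-5/16,0]$, which completes the induction. The second coordinates of the sites increase from $b_1$ and are at most $b_N$. So all sites lie in $[-1,0]\times[0,1]$.

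\subsection{Proving that the nearest site identifies the leaf}

\begin{claim}\label{cl:margin}
Let $q=(x,\ell_m(x))$ with $x\in[0,1]$. Then $|q-P_k|^2\ge|q-P_m|^2+d^2/8$ for every $k\ne m$.
\end{claim}
\begin{proof}
The height of $P_{k+1}$ above $\ell_k$ is $\Gamma_k(u_{k+1})=\lambda_k(1+a_k^2)$. Also $\langle q-P_k,(-a_k,1)\rangle=\ell_m(x)-\ell_k(x)$. Expanding the square gives
\[
|q-P_{k+1}|^2-|q-P_k|^2=\lambda_k\Big[\Gamma_k(u_{k+1})-2\big(\ell_m(x)-\ell_k(x)\big)\Big].
\]
We bound the bracket using \eqref{eq:gap}.

\noindent{\bf Case 1: $k\ge m$.} Then $\ell_m(x)\le\ell_k(x)$, and the bracket is at least $3d_k/4$.

\noindent{\bf Case 2: $k<m$.} Then $\ell_m(x)-\ell_k(x)\ge\Gamma_k(x)\ge3d_k/4$, and the bracket is at most $5d_k/4-3d_k/2=-d_k/4$.

Since $\lambda_k\ge d_k/2$, each step of the index away from $m$ increases the squared distance by at least $d^2/8$.
\end{proof}

Move each site $P_k$ by at most $3\rho$ to a grid point whose first coordinate, read as an integer, has the parity of $k$. Rounding moves a query by at most $2\rho$. All distances involved are less than $3$, so each squared distance changes by at most $30\rho$. Since $60\rho<d^2/8$, Claim~\ref{cl:margin} shows that site $m$ remains the unique nearest site to every query generated from leaf $m$.

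Both the index and the coordinates of that site reveal $m\bmod2$. A nearest neighbor data structure therefore wins the parity game with probability at least $2/3$. By Corollary~\ref{cor:game}, its query time exceeds $L-2=\Omega(\tau)$.

\end{document}
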